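# Singularity of harmonic measures for rational maps and conformal repellers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a counterpart, on the dynamical side of Sullivan's dictionary, of the singularity conjecture for random walks on discrete groups. Let $f$ be a rational map whose Julia set is not contained in its postcritical set. Consider an invariant random walk of finite range on a graph of iterated preimages, subject to an escape condition. Unless $f$ is a power map, a Chebyshev map, or a Lattès map, the harmonic measure of the walk is singular to every conformal measure, and its dimension is less than the hyperbolic dimension of $f$. The walk may move between levels in both directions, and it need not be reversible or irreducible. On the tile graph of a conformal repeller, full dimension can be attained exactly when the repeller is linear. The proof compares two rates of decay for determinants formed from harmonic measures.

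**Contents.** 1. Introduction. 2. Preliminaries. 3. Random walks on graphs of preimages. 4. Determinants of harmonic measures. 5. Blow-ups of the harmonic measure. 6. Fractal dimension of the harmonic measure. 7. Self-similarity graphs and tile graphs.

## 1. Introduction

A boundary measure produced by finitely many local rules is expected to differ from the natural geometric measure. For finitely supported random walks on discrete groups, this is the singularity conjecture of V. A. Kaimanovich and V. Le Prince [KL11]. S. Blachère, P. Haïssinsky, and P. Mathieu [BHM11] related it to the dimension of the harmonic measure, and a version asserting that the dimension drops is stated in [GL23]. In 2026 the conjecture was proved for cocompact Fuchsian groups by T. Bénard [Be26] and by P. Kosenko and G. Tiozzo [KT26]. N. Bogachev [Bo26] extended the second proof to cocompact Kleinian groups.

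On the other side of Sullivan's dictionary, the basic result is due to A. Zdunik [Zd90]. The measure of maximal entropy of a rational map has smaller dimension than the Julia set, except for power maps, Chebyshev maps, and Lattès maps. This measure is the harmonic measure of one particular walk, the uniform descent along a geometric coding tree; see [PUZ89].

The analogs of Cayley graphs have horizontal edges as well. They include the self-similarity graphs of V. Nekrashevych [Ne05] and the graphs of P. Haïssinsky and K. M. Pilgrim [HP09] and of M. Bonk and D. Meyer [BM17]. Walks on such graphs were studied by Kaimanovich [Ka03] for the Sierpiński gasket, and by S.-L. Kong, K.-S. Lau, and T.-K. L. Wong [KLW17] for self-similar sets. In that linear setting the natural walks produce the Hausdorff measure. Z. Li and R. Qiu [LQ24] introduced shift-invariant one-sided walks on the tile graph of a distance-expanding map, and computed the packing dimension of their harmonic measures in a visual metric. These works leave open whether such a harmonic measure can be conformal when the map is nonlinear. This article shows that it cannot.

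We treat two kinds of systems $(X,f)$. Each comes with an open set $\Omega\subseteq\widehat{\mathbb C}$.

**(R)** The map $f$ is rational of degree $d\ge2$, and $X$ is its Julia set. Let $\operatorname{post}(f)$ be the closure of the union of the forward orbits of the critical values. We assume that $X\not\subseteq\operatorname{post}(f)$. The set $\Omega$ is the union of the components of $\widehat{\mathbb C}\setminus\operatorname{post}(f)$ that meet $X$. The system is *exceptional* if $f$ is a Lattès map or is conjugate to $z^{\pm d}$ or to $\pm T_d$, where $T_d$ is the Chebyshev polynomial.

**(E)** The pair $(X,f)$ is a *conformal repeller*. That is, $X\subseteq\mathbb C$ is compact and infinite, $f$ is holomorphic near $X$, the map $f\colon X\to X$ is open and topologically transitive, and $|(f^n)'|>1$ on $X$ for some $n$. The set $\Omega$ is a small neighborhood of $X$, specified in Subsection 2.1. The system is *exceptional* if it is *linear* in the sense of Sullivan [Su86]: $X$ is covered by holomorphic charts in which $f$ and the changes of chart are affine near every point of $X$.

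In both cases $f^{-1}(\Omega)\subseteq\Omega$, and $f\colon f^{-1}(\Omega)\to\Omega$ is a finite covering. Fix a finite set $S$ and points $x_s\in\Omega$, $s\in S$. Put
$$\Gamma_n:=\{(s,n,y):s\in S,\ y\in f^{-n}(x_s)\},\qquad \Gamma:=\bigsqcup_{n\ge0}\Gamma_n .$$
A vertex $u=(s,n,y)$ has *level* $|u|:=n$ and *position* $z(u):=y$. For $n\geq1$ its *shift* is $\sigma u:=(s,n-1,f(y))$.

A *move* from $u$ to $v$ is a path in $\Omega$ from $z(u)$ to $z(v)$. If $\sigma^nu'=u$, then the move has a unique lift under $f^n$ that starts at $z(u')$. This lift is a move from $u'$ to a vertex $v'$ with $\sigma^nv'=v$.

Let $\{Z_j\}$ be a Markov chain on $\Gamma$ with transition probability $P$.

**Assumptions.** There is an integer $N\ge0$ with the following properties.

- **(W1)** Each $u\in\Gamma_N$ carries a probability distribution on finitely many moves that start at $u$. From a vertex $u'$ with $\sigma^nu'=u$, $n\geq 0$, the walk draws one of these moves and follows its lift.
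- **(W2)** From each vertex of level less than $N$, the walk has finitely many possible steps, and it can reach a level at least $N$.
- **(W3)** From each $u\in\Gamma_N$, the following event has positive probability: $|Z_j|\ge N$ for all $j$, $|Z_j|\to\infty$, and $z(Z_j)$ converges to a point of $\Omega$.

Assumption (W1) plays the role of finite support and group invariance. Assumption (W2) excludes traps near the root. Assumption (W3) says that the walk can escape to a point off the postcritical set.

Under the Assumptions, $z(Z_j)$ converges almost surely to a point $Z_\infty\in X$ (Corollary 3.3). The *harmonic measure* $\nu_u$ is the law of $Z_\infty$ when $Z_0=u$. We fix an arbitrary vertex $o$ and write $\nu:=\nu_o$. By $\dim_H\nu$ and $\dim_P\nu$ we mean the infima of the Hausdorff and packing dimensions of Borel sets of full measure. Let $\delta_*$ be the least exponent of a conformal measure on $X$. It equals the hyperbolic dimension of $f$ in case (R), and $\dim_HX$ in case (E).

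**Theorem 1.1.** *Suppose that $(X,f)$ is a system of type (R) or (E) that is not exceptional, and that $P$ satisfies the Assumptions. Then $\nu$ is singular with respect to every conformal measure, and*
$$\dim_H\nu<\delta_*\le\dim_HX .$$
*In case (E), we also have $\dim_P\nu<\dim_HX$.*

The next two theorems apply this to standard graphs and show that the exceptions are necessary.

In case (R), suppose that a point $x_0\in\Omega$ is joined to its $d$ preimages by paths $\gamma_1,\dots,\gamma_d$ in $\Omega$. Such paths exist whenever $\operatorname{post}(f)$ does not separate the sphere, for instance for every geometrically finite map and for the Feigenbaum polynomial. Fix also finitely many loops in $\Omega$ at $x_0$, and let $x_0$ be the only base point. The lifts of these paths and loops under all iterates of $f$ are the edges of a *self-similarity graph* on $\Gamma$. The lifts of the $\gamma_i$ form a $d$-ary spanning tree.

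Assign a nonnegative weight to each orientation of each path and loop, with positive weights for the $\gamma_i$ oriented away from $x_0$. Lifts inherit these weights. The *weighted walk* leaves a vertex along an oriented edge with probability proportional to its weight. We call it *nonamenable* if $P^n(u,v)\le C\theta^n$ for all $u,v,n$ and some constants $C>0$ and $\theta<1$. The simple random walk, every walk with symmetric weights, and every walk that only descends the tree are nonamenable.

**Theorem 1.2.** *Every nonamenable weighted walk on a self-similarity graph satisfies the Assumptions. Hence, if $f$ is not exceptional, its harmonic measure is singular to every conformal measure and has Hausdorff dimension less than $\delta_*$. If $f$ is exceptional, then the harmonic measure of the uniform descent is equivalent to a conformal measure.*

For example, let $f$ be postcritically finite with Julia set $\widehat{\mathbb C}$, which is an analog of a cocompact Kleinian group. The harmonic measure of the simple random walk is then singular to area unless $f$ is a Lattès map. Applied to the uniform descent, Theorem 1.2 recovers Zdunik's theorem for the maps considered here. We prove nothing for maps with $X\subseteq\operatorname{post}(f)$.

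In case (E), fix a Markov partition of sufficiently small mesh and consider the *tile graph* of [LQ24]. Its vertices are the admissible words $u$, each of which determines a tile $A_u\subseteq X$. Two words are adjacent if their tiles meet and their lengths differ by at most one. The shift $\sigma$ deletes the first letter. We call a walk on this graph *regular* if

- its steps have bounded length in the graph;
- $\sigma_*P(u,\cdot)=P(\sigma u,\cdot)$ for all sufficiently long words $u$;
- it steps from each word to each of its children with positive probability;
- it is transient.

All walks of [LQ24] are regular, and so is the simple random walk.

**Theorem 1.3.** *Let $(X,f)$ be a conformal repeller of dimension $\delta$. If it is not linear, then the harmonic measure of every regular walk on the tile graph is singular to the Hausdorff measure $\mathcal H^\delta|_X$ and has packing dimension less than $\delta$. If it is linear, then some regular walk has harmonic measure equivalent to $\mathcal H^\delta|_X$.*

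This covers real-analytic expanding circle maps and all hyperbolic rational maps. Among the latter, only the conjugates of $z^{\pm d}$ are linear, by Lemma 2.1.

The proofs for groups do not transfer directly. The argument of [KT26] uses ergodicity on pairs of boundary points, and that of [Be26] uses finite covers of a closed surface. Our argument is local. Pull $\nu$ back to a fixed disc by $k$ inverse branches, test the resulting measures against $k$ functions supported in a ball of radius $t$, and take the determinant. We show that it is $O(t^{ck^2})$, and $O(t^{ck^3})$ if $X$ lies locally in an analytic curve. If the pullbacks of $\nu$ could approximate a conformal measure, then nonlinearity would produce determinants of size at least $t^{Ck^{3/2}}$ and $t^{Ck^2}$, respectively. So $\nu$ differs from the conformal measure by a definite amount at a positive proportion of scales.

Several ingredients have precedents. The cancellation of coinciding walkers in a determinant goes back to S. Karlin and J. McGregor [KM59]; see also [Fo01]. Factoring a walk through a thin wall of vertices is central in [KT26]. Periodic orbits near homoclinic orbits are used to detect nonlinearity in [EvS11] and [JX23]. The passage from a discrepancy at many scales to a drop in dimension follows an idea of J. Bourgain [Bou87].

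The article is arranged as follows. Section 2 collects facts from conformal dynamics, and Section 3 describes the geometry of the walk. Section 4 proves the upper bound for determinants. Section 5 deduces that no blow-up of $\nu$ has a positive continuous density with respect to a conformal measure. Theorem 1.1 is proved in Section 6, and Theorems 1.2 and 1.3 in Section 7.

## 2. Preliminaries

Distances, discs, and the norm $\|\cdot\|$ of a derivative are spherical unless stated otherwise. For a disc $U$, we write $tU$ for the concentric disc with $t$ times the radius. The notation $a\lesssim b$ means $a\le Cb$ for a constant $C$, and $a\asymp b$ means $a\lesssim b\lesssim a$.

### 2.1. Inverse branches

In case (E), choose a conformal metric in which $f$ expands near $X$. Let $\Omega$ be a thin neighborhood of $X$ of constant width in this metric, and let $f^{-1}$ refer to preimages near $X$. Then $f^{-1}(X)=X$, and $f\colon f^{-1}(\Omega)\to\Omega$ is a finite covering; see [PU10, Section 6.1]. In case (R), the set $\Omega$ meets no rotation domain, because the boundaries of these domains lie in $\operatorname{post}(f)$. In both cases every component of $\Omega$ meets $X$.

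A *branch of order $n$* on a simply connected domain $V\subseteq\Omega$ is a holomorphic map $g\colon V\to\Omega$ with $f^n\circ g=\mathrm{id}$. It is univalent, and $g(y)\in X$ if and only if $y\in X$. There are finitely many branches of each order, and those of equal order have disjoint images. For a compact set $E\subseteq V$ we use three standard facts.

- **(F1)** The maximum of $\|g'\|$ on $E$ tends to $0$, uniformly, as the order of $g$ tends to infinity. In case (R), this is the Shrinking Lemma of [LM97].
- **(F2)** The functions $\log\|g'\|$ are uniformly Lipschitz on $E$. For $y\in E$ and $t\le t_0(E)$, the set $g(B(y,t))$ lies between two discs about $g(y)$ of radii $\asymp t\|g'(y)\|$. This follows from (F1) and Koebe's theorem.
- **(F3)** The set $X$ has no isolated points, and the backward orbit of each of its points is dense in it. Hence, if $V$ meets $X$ and $U$ is an open set meeting $X$, then branches of arbitrarily high order map $E$ into $U$.

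A *chart disc* is a domain $D$ with a conformal coordinate identifying it with the unit disc, such that $0$ corresponds to a point of $X$ and the inverse of the coordinate extends univalently to a larger disc with values in $\Omega$. Let $\mathcal G(D)$ be the semigroup of branches $h$ on $D$ with $\overline{h(D)}\subseteq D$.

Each $h\in\mathcal G(D)$ has a unique fixed point $p_h\in X\cap D$, with multiplier $0<|\lambda_h|<1$. In the coordinate of $D$, the Koenigs map
$$\psi_h:=\lim_{n\to\infty}\lambda_h^{-n}(h^n-p_h)$$
is univalent on $D$ and satisfies $\psi_h\circ h=\lambda_h\psi_h$.

### 2.2. Affine structures

The following lemma is essentially known; compare [JX23].

**Lemma 2.1.** *Suppose that $\psi$ is univalent on a chart disc $D$, and that $\psi\circ h$ is an affine function of $\psi$ for every $h\in\mathcal G(D)$. Then the system is exceptional.*

*Proof.* In case (E), use as charts the maps $\psi\circ g$, where $g$ is a branch from a small disc $V$ centered in $X$ into $D$. They cover $X$ by (F3). Let $g$ and $\tilde g$ be two such branches on $V$, and choose a branch $e$ on $D$ with $\overline{e(D)}\subseteq V$. Then $g\circ e$ and $\tilde g\circ e$ belong to $\mathcal G(D)$. So $\psi\circ\tilde g$ is an affine function of $\psi\circ g$ on $e(D)$, and hence on $V$. The composition of a chart with a local inverse of $f$ is again a chart, so $f$ is affine in these charts.

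In case (R), take $h_1,h_2\in\mathcal G(D)$ with disjoint images. Passing to powers, we may assume that they have the same order $n$. Normalize $\psi(p_{h_1})=0$. Then $\psi\circ h_1=\lambda\psi$ and $\psi\circ h_2=\lambda(a\psi+b)$ with $a,b\ne0$. The map $L:=\psi^{-1}$ extends to the Poincaré function of $f^n$ on $\mathbb C$, which satisfies $L(\zeta/\lambda)=f^n(L(\zeta))$.

The identity $f^n\circ h_2=\mathrm{id}$ gives $L(a\zeta+b)=L(\zeta)$. Hence
$$L(a\zeta+b/\lambda)=f^n(L(a\lambda\zeta+b))=f^n(L(\lambda\zeta))=L(\zeta).$$
Thus $b/\lambda-b\neq0$ is a period of $L$. By Ritt's theorem ([Ri22]; see [EvS11, Lemma 2]), a rational map with a periodic Poincaré function is exceptional. So $f^n$ is exceptional, and therefore so is $f$. $\square$

### 2.3. Conformal measures and nested partitions

A probability measure $m$ on $X$ is *conformal of exponent $\delta$* if $m(f(A))=\int_A\|f'\|^\delta\,dm$ for every Borel set $A$ on which $f$ is injective. Then $\delta>0$ and $\operatorname{supp}m=X$.

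In case (R), the least exponent exists and equals the hyperbolic dimension, which is the supremum of the dimensions of the hyperbolic subsets of $X$ ([DU91], [Pr93]; see [PU10, Chapter 12]). In case (E), the conformal measure is unique, its exponent is $\delta=\dim_HX$, and it is equivalent to $\mathcal H^\delta|_X$.

For a branch $g$ and a measure $\mu$, put $g^*\mu(A):=\mu(g(A))$. Thus $g^*m=\|g'\|^\delta m$.

By [KRS12, Theorem 2.1], there are nested finite Borel partitions $\mathcal Q_n$ of $X$, $n\ge0$, such that each $Q\in\mathcal Q_n$ contains a point $x_Q$ with
$$X\cap B(x_Q,4^{-n}/6)\subseteq Q,\qquad \operatorname{diam}Q<3\cdot4^{-n}. \tag{2.1}$$
We call their elements *cubes*, and write $Q_n(x)$ for the cube of $\mathcal Q_n$ containing $x$.

## 3. Random walks on graphs of preimages

In Sections 3–6, the walk satisfies the Assumptions. The *size* of a vertex $u$ of level $n$ is
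$$r(u):=\|(f^n)'(z(u))\|^{-1}.$$

**Lemma 3.1.** *There is a constant $C_0>1$ with the following properties.*

1. *If $P(u,v)>0$, then $\bigl||u|-|v|\bigr|\le C_0$, $\;C_0^{-1}\le r(u)/r(v)\le C_0$, and $\operatorname{dist}(z(u),z(v))\le C_0\min\{r(u),r(v)\}$. If $|u|\ge N$, the last bound also holds for the diameter of each move that the walk can use from $u$ to $v$.*
2. *We have $\operatorname{dist}(z(u),X)\le C_0r(u)$, and $r(u)\to0$ uniformly as $|u|\to\infty$.*
3. *A disc of radius $t$ contains the positions of at most $C_0$ vertices with $t\le r(u)\le2t$.*
4. *For each $n$, $\sum_{|u|=n}r(u)^2\le C_0$.*

*The proof uses only (W1) and (W2).*

*Proof.* (1) The finitely many steps that start below level $N$ only affect the constant. Every other move has the form $g\circ\gamma$, where $\gamma$ is one of the finitely many moves in (W1) and $g$ is a branch continued along $\gamma$. By (F2), applied on finitely many discs covering $\gamma$, the values of $\|g'\|$ along $\gamma$ are comparable to each other. So they are comparable to $r(u)$ and to $r(v)$, and (1) follows.

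(2) Join each $x_s$ to $X$ by a path in $\Omega$ and argue in the same way. The second statement follows from (F1).

(3) It suffices to treat vertices with a fixed first entry $s\in S$. Take a disc $U$ about $x_s$ with $\overline{2U}\subseteq\Omega$. Let $g_u$ be the branch of order $|u|$ on $2U$ with $g_u(x_s)=z(u)$. By (F2), $g_u(U)\supseteq B(z(u),c\,r(u))$ for a constant $c>0$. It is enough to bound the number of vertices with sizes in $[t,2t]$ and positions in a disc of radius $ct/2$.

Let $u$ be one of them with least level, and let $u'$ be any other. Then $z(u')\in g_u(U)$. The map $h:=f^{|u|}\circ g_{u'}$ is a branch of order $|u'|-|u|$, with $z(u')=g_u(h(x_s))$ and $\|h'(x_s)\|\asymp1$. By (F1), the order of $h$ is bounded. So $h$ belongs to a fixed finite set, and it determines $u'$.

(4) For fixed $s$ and level, the sets $g_u(U)$ are disjoint and have area $\asymp r(u)^2$. $\square$

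The next lemma spreads (W3) over the whole graph.

**Lemma 3.2.** *There are constants $\epsilon\in(0,1)$ and $K>1$, and finitely many discs $U_i$ with $\overline{2U_i}\subseteq\Omega$, such that the following holds. For each vertex $u$ with $|u|\ge N$, there is a branch $g$ on some $U_i$ with $K^{-1}r(u)\le\|g'\|\le Kr(u)$ on $U_i$ such that, with probability at least $\epsilon$, the walk from $u$ satisfies:*

- *$\operatorname{dist}(z(Z_j),z(u))\le Kr(u)$ and $r(Z_j)\le Kr(u)$ for all $j$;*
- *$|Z_j|\to\infty$, and $z(Z_j)$ converges to a point of $g(\frac14U_i)$.*

*Proof.* Fix $u_0\in\Gamma_N$. On the event in (W3), the diameters of the moves tend to $0$. By countable additivity, there are a disc $U$ with $\overline{2U}\subseteq\Omega$ and a finite sequence of moves such that the following event has positive probability. The walk from $u_0$ stays in levels at least $N$, and its level tends to infinity. It begins with the given sequence, all its later moves lie in $U$, and it converges to a point of $\frac14U$.

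Let $\sigma^nu=u_0$. By (W1), the lifts from $u$ of the trajectories in this event form an event of the same probability for the walk from $u$. The lift of the initial sequence selects a branch $g$ of order $n$ on $U$, and all later lifted moves lie in $g(U)$. By Lemma 3.1(1) and (F2), $\|g'\|\asymp r(u)$ on $U$. The later vertices have size $\lesssim r(u)$, since $r$ is bounded on $\Gamma$. The lemma follows because $\Gamma_N$ is finite. $\square$

**Corollary 3.3.** *From every vertex, almost surely, $|Z_j|\to\infty$ and $z(Z_j)$ converges to a point of $X$.*

*Proof.* By Lemma 3.2 and (W2), the probability that $|Z_j|\to\infty$ and $z(Z_j)$ converges is bounded below, uniformly in the starting vertex. By Lévy's zero–one law it equals $1$. The limit lies in $X$ by Lemma 3.1(2). $\square$

## 4. Determinants of harmonic measures

Fix a chart disc $D$. In this section and the next, points of $D$ are identified with their coordinates, and $B(x,t)$ is a Euclidean ball. We say that $D$ is of *real type* if $X\cap D\subseteq\mathbb R$.

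Let $\mathcal M(D)$ be the closure of
$$\{c\,g^*\nu: c>0,\ g\text{ a branch on }D\}$$
in the space of Radon measures on $D$ with the vague topology. We call its elements *blow-ups* of $\nu$. If $\mu\in\mathcal M(D)$ and $h\in\mathcal G(D)$, then $h^*\mu\in\mathcal M(D)$. The restriction of $\mu$ to a smaller chart disc $D'$ belongs to $\mathcal M(D')$.

**Proposition 4.1.** *There are constants $c>0$ and $k_0$, depending only on $P$ and $D$, with the following property. Let $x\in X\cap D$ and $k\ge k_0$, and let $\mu_1,\dots,\mu_k$ be complex linear combinations of elements of $\mathcal M(D)$. Then there is a constant $C$ such that*
$$\Bigl|\det\Bigl(\int\ell_j\,d\mu_i\Bigr)_{i,j=1}^k\Bigr|\le C\,t^{ck^2}$$
*for all small $t>0$ and all $\ell_1,\dots,\ell_k\in C_c(B(x,t))$ with $|\ell_j|\le1$. If $D$ is of real type, then $k^2$ can be replaced by $k^3$.*

*Proof.* The Euclidean and spherical metrics are comparable near $\overline D$. So there is a constant $K_1\ge\max\{C_0,K\}$, depending only on $P$ and $D$, such that the distance bounds in Lemmas 3.1 and 3.2 hold in the Euclidean metric with constant $K_1$, for small vertices with positions in $D$.

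Define the *tent* and its *wall* by
$$T(t):=\{u: z(u)\in B(x,t),\ r(u)<t\},\qquad W(t):=\{v\in T(t):|z(v)-x|\ge t-K_1r(v)\}.$$
Fix $\rho>0$ so small that these bounds apply in $T(\rho)$, that $\overline{B(x,3K_1\rho)}\subseteq D$, and that all vertices of $T(\rho)$ have level greater than $N+C_0+|o|$.

*Step 1: walls.* Let $t\le\rho$. A step from $u\notin T(t)$ to $v\in T(t)$ lands in $W(t)$. Indeed, either $r(u)\ge t$, and then $K_1r(v)\ge t$; or $|z(u)-x|\ge t$, and then $|z(v)-x|\ge t-K_1r(v)$.

Put $a:=1$ in general, and $a:=1/2$ if $D$ is of real type. We claim that
$$\#\{v\in W(t):r(v)\ge bt\}\le C_1b^{-a}\qquad(0<b\le1), \tag{4.1}$$
where $C_1$ depends only on $P$ and $D$.

For $t'\le t$, the vertices of $W(t)$ with sizes in $[t',2t']$ lie within $2K_1t'$ of the circle $|z-x|=t$. By Lemma 3.1(3), there are $O(t/t')$ of them. Summing over $t'=2^ibt$ gives (4.1) with $a=1$.

In the real case these vertices also lie within $2K_1t'$ of $\mathbb R$, by Lemma 3.1(2). So they lie within $O(t')$ of the two points $x\pm t$, and there are $O(1)$ of them. The sum is then $O(\log(2/b))=O(b^{-1/2})$.

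*Step 2: a decomposition that does not depend on the branch.* For $v\in T(\rho)$, define
$$\eta_v(A):=\mathbb P_v\bigl(Z_j\in T(\rho)\text{ for all }j,\ Z_\infty\in A\bigr).$$
This measure is supported in $\overline{B(x,\rho)}$. Put $\rho_1:=\rho/(K_1+1)$. By Lemma 3.2, $\eta_v$ has mass at least $\epsilon$ for all $v\in T(\rho_1)$.

We claim that for every branch $g$ on $D$ there are numbers $a_v\ge0$ with
$$g^*\nu=\sum_{v\in W(\rho_1)}a_v\eta_v\ \text{ on }B(x,\rho_1),\qquad \sum_va_v\le\epsilon^{-1}g^*\nu\bigl(\overline{B(x,\rho)}\bigr). \tag{4.2}$$

Let $n$ be the order of $g$. For $u=(s,j,y)$ with $y\in D$, put $gu:=(s,j+n,g(y))$. Every move that the walk can use from or to a vertex of $T(\rho)$ lies in $D$. By (W1), the steps from $gu$ with $u\in T(\rho)$ are therefore the images under $g$ of the steps from $u$, with the same probabilities. A step into $gv$ with $v\in T(\rho)$ starts at a level at least $N+n$. So it is the lift of a move into $v$, and it starts at a vertex of the form $gu$.

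Start the walk at $o$, which is not in $gT(\rho)$. Let $\tau_1$ be the time of its first visit to $gT(\rho_1)$. Let $\tau_i'$ be the first time after $\tau_i$ at which it is outside $gT(\rho)$, and let $\tau_{i+1}$ be the time of its next visit to $gT(\rho_1)$. By Step 1, $Z_{\tau_i}\in gW(\rho_1)$ whenever $\tau_i<\infty$. Put
$$a_v:=\sum_i\mathbb P_o(\tau_i<\infty,\ Z_{\tau_i}=gv).$$
The events $\{\tau_i<\infty=\tau_i'\}$ are disjoint, so the strong Markov property gives
$$\sum_va_v\eta_v(A)=\mathbb P_o\bigl(\tau_i<\infty=\tau_i'\text{ for some }i,\ Z_\infty\in g(A)\bigr)\le g^*\nu(A).$$
Taking $A=\overline{B(x,\rho)}$ proves the inequality in (4.2).

Suppose that $Z_\infty\in g(B(x,\rho_1))$. For large $j$ we then have $Z_j=g(\sigma^nZ_j)$ and $\sigma^nZ_j\in T(\rho_1)$, because the level tends to infinity. So the last display is an equality for $A\subseteq B(x,\rho_1)$. This proves (4.2).

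*Step 3: passing through many walls.* Put $b:=(2C_1/k)^{1/a}$, and choose $k_0$ so that $2K_1b\le1/2$ for $k\ge k_0$. Put
$$t_i:=(1-2K_1b)^i\rho_1 .$$
Call $v\in W(t_i)$ *small* if $r(v)<bt_i$. By (4.1), at most $k/2$ vertices of $W(t_i)$ are not small.

A small vertex $v$ satisfies $|z(v)-x|>(1-K_1b)t_i$. By Lemma 3.2, with probability at least $\epsilon$ the walk from $v$ stays within distance $K_1bt_i$ of $z(v)$ forever. In that event it never visits $T(t_{i+1})$.

Let $t\le\rho_1$ and $\ell_1,\dots,\ell_k$ be as in the statement, and let $J$ be the largest index with $t_J\ge t$. Define
$$I(v):=\Bigl(\int\ell_j\,d\eta_v\Bigr)_{j=1}^k\in\mathbb C^k,\qquad \Delta_i:=\sup_{v_1,\dots,v_k\in W(t_i)}\bigl|\det\bigl(I(v_1),\dots,I(v_k)\bigr)\bigr|\le k!.$$
For $i<J$ and $v\in W(t_i)$, let $H_i(v,w)$ be the probability that the walk from $v$ visits $T(t_{i+1})$ before leaving $T(\rho)$, and that its first visit is at $w$. Such a vertex $w$ lies in $W(t_{i+1})$. This follows from Step 1, or directly from the definition if $v$ is already in $T(t_{i+1})$.

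A trajectory that converges to a point of $B(x,t)$ must visit $T(t_{i+1})$. Hence $I(v)=\sum_wH_i(v,w)I(w)$, and multilinearity gives
$$\bigl|\det\bigl(I(v_1),\dots,I(v_k)\bigr)\bigr|\le\Delta_{i+1}\prod_{l=1}^k\sum_wH_i(v_l,w).$$
If two of the $v_l$ coincide, the left side is zero. Otherwise at least $k/2$ of them are small, and each small vertex contributes a factor at most $1-\epsilon$. Therefore
$$\Delta_i\le(1-\epsilon)^{k/2}\Delta_{i+1}.$$

Since $t_{J+1}<t$, we have $4K_1b(J+1)\ge\log(\rho_1/t)$. It follows that
$$\Delta_0\le k!\,(1-\epsilon)^{kJ/2}\le k!\,(1-\epsilon)^{-k/2}(t/\rho_1)^{ck^{1+1/a}},\qquad c:=\frac{|\log(1-\epsilon)|}{8K_1(2C_1)^{1/a}}.$$

Finally, let each $\mu_i$ be a positive multiple of some $g_i^*\nu$. By (4.2) and multilinearity,
$$\Bigl|\det\Bigl(\int\ell_j\,d\mu_i\Bigr)\Bigr|\le\epsilon^{-k}\Delta_0\prod_{i=1}^k\mu_i\bigl(\overline{B(x,\rho)}\bigr).$$
This inequality passes to vague limits, because the mass of a compact set is upper semicontinuous. Linear combinations are handled by multilinearity again. $\square$

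## 5. Blow-ups of the harmonic measure

In this section the system is not exceptional, and $m$ is a conformal measure of exponent $\delta$. The goal is the following statement.

**Theorem 5.1.** *For every chart disc $D$, no element of $\mathcal M(D)$ has the form $\varphi m$ with $\varphi$ positive and continuous on $D$.*

We say that $D$ is of *planar type* if no real-analytic function on $D$ other than $0$ vanishes on $X\cap D$. Every chart disc contains one of planar or real type.

To see this, suppose that a nonzero real-analytic function, which we may take real-valued, vanishes on $X\cap D$. Its partial derivatives cannot all vanish on $X\cap D$. So one of them, possibly of order zero, vanishes on $X\cap D$ and has nonzero gradient at some $y\in X\cap D$. Near $y$, the set $X$ then lies in a regular analytic arc, which a holomorphic coordinate straightens.

### 5.1. Taylor coefficients of changes of linearizing coordinates

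Fix a chart disc $D$ and a number $\alpha>0$, and write $\mathcal G:=\mathcal G(D)$. For $h_0,h_1\in\mathcal G$, put
$$F_{h_1,h_0}:=\bigl((\psi_{h_1}\circ\psi_{h_0}^{-1})'\bigr)^\alpha,$$
with any holomorphic determination on the simply connected domain $\psi_{h_0}(D)$.

**Lemma 5.2.** *For some $h_0,h_1\in\mathcal G$, the function $F_{h_1,h_0}$ is not a polynomial.*

*Proof.* Suppose that all these functions are polynomials. Fix $h_0,h_1$, and put $\Psi:=\psi_{h_1}\circ\psi_{h_0}^{-1}$, $F:=F_{h_1,h_0}$, and $\tilde F:=F_{h_0,h_1}$. By the chain rule, $F\cdot(\tilde F\circ\Psi)$ is a nonzero constant.

If $F$ is not constant, take a polygonal path from $0$ to a zero of $F$ that meets no zero before its endpoint. Along this path $\Psi'$ continues analytically, with $|\Psi'|=|F|^{1/\alpha}$ bounded. So $\Psi$ continues analytically and stays bounded. Then $F\cdot(\tilde F\circ\Psi)$ tends to $0$ at the endpoint, which is a contradiction.

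Hence $\Psi$ is affine for all $h_0,h_1$. Every $h_1\in\mathcal G$ is then affine in the coordinate $\psi_{h_0}$, contrary to Lemma 2.1. $\square$

**Lemma 5.3.** *For every $q\ge1$, there are $h,h_1\in\mathcal G$ such that the Taylor coefficients $a_0,\dots,a_{q-1}$ of $F_{h_1,h}$ at $0$ are all nonzero. If $D$ is of planar type, then we may also require that $(\lambda_h/\overline{\lambda_h})^i\ne1$ for $1\le i\le2q$.*

*Proof.* Take $h_0,h_1$ from Lemma 5.2. Write $F:=F_{h_1,h_0}$, $p:=p_{h_0}$, $\lambda:=\lambda_{h_0}$, and $\psi:=\psi_{h_0}$. No derivative of $F$ vanishes identically. By (F3), there is $e\in\mathcal G$ such that $F^{(j)}\circ\psi$ has no zero on $\overline{e(D)}$ for $0\le j<q$.

Fix $g\in\mathcal G$, and consider $e_n:=e\circ g\circ h_0^n\in\mathcal G$. As $n\to\infty$,
$$p_{e_n}\to e(g(p)),\qquad \lambda_{e_n}/\lambda^n\to(\psi\circ e\circ g)'(p)\neq0. \tag{5.1}$$
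The second limit follows from the first, the chain rule, and $\lambda^{-n}(h_0^n)'\to\psi'$.

We have $\psi_{e_n}=\lambda_{e_n}^{-1}\chi_n\circ h_0^n$, where $\chi_n:=\psi_{e_n}\circ e\circ g$ is univalent on $D$. By Koebe's theorem,
$$\frac{\chi_n(z)-\chi_n(p)}{\chi_n'(p)}=(z-p)+O(|z-p|^2)$$
near $p$, uniformly in $n$. So there are affine functions $\tilde\psi_n$ of $\psi_{e_n}$ that converge to $\psi$ locally uniformly.

The $j$-th Taylor coefficient of $F_{h_1,e_n}$ at $0$ is a nonzero multiple of the $j$-th derivative of $((\psi_{h_1}\circ\tilde\psi_n^{-1})')^\alpha$ at $\tilde\psi_n(p_{e_n})$. The modulus of this derivative tends to $|F^{(j)}(\psi(e(g(p))))|$, which is nonzero for $j<q$. Thus $h=e_n$ has the first property for every $g$ and all large $n$.

Now let $D$ be of planar type, and put $M:=(2q)!$. If the second property cannot be achieved, then for every $g$ the number $\lambda_{e_n}^M$ is real for all large $n$. By (5.1), $\lambda_{e_{n+1}}/\lambda_{e_n}\to\lambda$, so $\lambda^M$ is real. Put $\chi:=\psi\circ e$. By (5.1) again, $((\chi\circ g)'(p))^M$ is real for every $g\in\mathcal G$.

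For $g,\tilde g\in\mathcal G$,
$$\frac{(\chi\circ g)'}{\chi'}(\tilde g(p))=\frac{(\chi\circ g\circ\tilde g)'(p)}{(\chi\circ\tilde g)'(p)}.$$
The points $\tilde g(p)$ are dense in $X\cap D$ by (F3). So the holomorphic function $((\chi\circ g)'/\chi')^M$ is real on $X\cap D$. Since $D$ is of planar type, this function is real on all of $D$, and hence constant. Thus $\chi\circ g$ is an affine function of $\chi$ for every $g\in\mathcal G$, contrary to Lemma 2.1. $\square$

### 5.2. Proof of Theorem 5.1

Suppose that the theorem fails. By restriction, we may assume that $D$ is of planar or real type. Write the spherical metric as $\omega|dz|$, and put $m_0:=\omega^{-\delta}m$ on $D$. Then $h^*m_0=|h'|^\delta m_0$ for $h\in\mathcal G$, and $\varphi m_0\in\mathcal M(D)$ for some positive continuous function $\varphi$.

For every $h_1\in\mathcal G$, we have the vague convergence
$$|\lambda_{h_1}|^{-n\delta}(h_1^n)^*(\varphi m_0)\to\varphi(p_{h_1})\,|\psi_{h_1}'|^\delta m_0 .$$
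Hence $|\psi_{h_1}'|^\delta m_0\in\mathcal M(D)$.

Put $\alpha:=\delta/2$ in the planar case and $\alpha:=\delta$ in the real case. Fix a large integer $q\geq k_0$, and take $h,h_1$ from Lemma 5.3. Write $\lambda:=\lambda_h$, and use $\zeta:=\psi_h$ as a coordinate. Put
$$m_1:=|\psi_h'|^\delta m_0,\qquad \Phi(\zeta):=|(\psi_{h_1}\circ\psi_h^{-1})'(\zeta)|^\delta .$$
Then $h^*m_1=|\lambda|^\delta m_1$ and $\Phi(\zeta)m_1=|\psi_{h_1}'|^\delta m_0$. Pulling back by powers of $h$ gives
$$\Phi(\lambda^n\zeta)\,m_1\in\mathcal M(D)\qquad(n\ge0). \tag{5.2}$$

*The planar case.* Near $0$ we have $\Phi=|F_{h_1,h}|^2=\sum_{j,l}a_j\overline{a_l}\,\zeta^j\bar\zeta^l$. By Lemma 5.3, the numbers $\lambda^j\bar\lambda^l$ with $j+l\le2q-2$ are distinct. Fix $j,l<q$. Take a polynomial $\sum_nR_nw^n$ that equals $1/(a_j\overline{a_l})$ at $\lambda^j\bar\lambda^l$ and vanishes at the other such numbers. Then
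$$\sum_nR_n\Phi(\lambda^n\zeta)=\zeta^j\bar\zeta^l+O(|\zeta|^{2q-1}).$$
This produces $k:=q^2$ functions, with distinct leading monomials of degree less than $2q$.

*The real case.* Each element of $\mathcal G$ maps $X\cap D$ into $\mathbb R$, and $X\cap D$ has an accumulation point in $D$. So these maps and their Koenigs maps are real on $(-1,1)$, and $\lambda$ is real. With the positive determination of $F_{h_1,h}$, we have $\Phi=\sum_ja_j\zeta^j$ for real $\zeta$ near $0$. The same interpolation, at the distinct numbers $\lambda^j$ with $j<q$, produces $k:=q$ functions of the form $\zeta^j+O(|\zeta|^q)$, $0\le j<q$, on the real axis.

In either case, call these functions $\Phi_1,\dots,\Phi_k$. Let $M_i$ be the leading monomial of $\Phi_i$ and $s_i$ its degree. By (5.2), each $\Phi_im_1$ is a linear combination of blow-ups.

The $M_i$ are linearly independent on $X\cap D=\operatorname{supp}m_1$. This follows from the definition of planar type, and in the real case from the fact that $X\cap D$ is infinite. So there are $\ell_1,\dots,\ell_k\in C_c(D)$ with $|\ell_j|\le1$ and $\det(\int\ell_jM_i\,dm_1)\ne0$.

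The functions $\ell_j\circ h^{-n}$, extended by zero, are supported in a ball about $p_h$ of radius $O(|\lambda|^n)$. Moreover,
$$\int(\ell_j\circ h^{-n})\,\Phi_i\,dm_1=|\lambda|^{n\delta}\int\ell_j\,\Phi_i(\lambda^n\zeta)\,dm_1=|\lambda|^{n\delta}M_i(\lambda^n)\Bigl(\int\ell_jM_i\,dm_1+o(1)\Bigr).$$
As $n\to\infty$, the determinant of these integrals therefore has modulus $\asymp|\lambda|^{n\sum_i(s_i+\delta)}$. Proposition 4.1, applied at $x=p_h$, now gives
$$cq^4\le\sum_i(s_i+\delta)\le q^2(2q+\delta)$$
in the planar case, and
$$cq^3\le\sum_i(s_i+\delta)\le q(q+\delta)$$
in the real case. The constant $c$ does not depend on $q$ or $h$. Both inequalities fail for large $q$, and the theorem follows. $\square$

## 6. Fractal dimension of the harmonic measure

We keep the hypotheses of Section 5 and return to the spherical metric. Take the discs $U_i$ from Lemma 3.2. In case (E), add finitely many discs so that the discs $\frac14U_i$ cover $X$. For a branch $g$ on $U_i$, write $r(g)$ for the value of $\|g'\|$ at the center.

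Given $\Lambda>1$, call a cube $Q\in\mathcal Q_n$ *good* if there is a branch $g$ on some $U_i$ with
$$Q\subseteq g(\tfrac12U_i),\qquad \Lambda^{-1}4^{-n}\le r(g)\le\Lambda4^{-n}.$$
By (2.1) and (F2), the set $g^{-1}(Q)$ then contains $X\cap B(g^{-1}(x_Q),c_\Lambda)$ for a constant $c_\Lambda>0$. Since $m$ has full support, it follows that
$$m(Q)\asymp r(g)^\delta\asymp4^{-n\delta}\qquad\text{for good }Q\in\mathcal Q_n. \tag{6.1}$$

### 6.1. Frequency of good cubes

**Lemma 6.1.** *If $\Lambda$ is large enough, then for $\nu$-a.e. $x$,*
$$\limsup_{n\to\infty}\frac1n\#\{j<n:Q_j(x)\text{ is good}\}\ge\epsilon/2. \tag{6.2}$$
*In case (E), every cube of sufficiently large generation is good.*

*Proof.* By (2.1) and (F2), there is a constant $A>1$ with the following property. If $x\in X\cap g(\frac14U_i)$ and $r(g)\ge A4^{-n}$, then $Q_n(x)\subseteq g(\frac12U_i)$.

In case (E), the derivative $\|(f^j)'(x)\|$ tends to infinity and changes by bounded factors. So for large $n$, uniformly in $x$, a branch along the orbit of $x$ satisfies these conditions together with $r(g)\lesssim4^{-n}$. This proves the last statement for large $\Lambda$.

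Now start the walk at any vertex $u$, and stop it when its size first becomes at most $AKC_04^{-n}$. For large $n$, the stopping vertex has level at least $N$ and size at least $AK4^{-n}$. By Lemma 3.2, with probability at least $\epsilon$ the point $Z_\infty$ lies in $g(\frac14U_i)$ for a branch with
$$A4^{-n}\le r(g)\le AK^2C_04^{-n}.$$
Take $\Lambda\ge AK^2C_0$. Then $Q_n(Z_\infty)$ is good with probability at least $\epsilon$ for all large $n$.

By the reverse Fatou lemma, the left side of (6.2) has $\nu_u$-integral at least $\epsilon$. So the set $E$ where (6.2) holds satisfies $\nu_u(E)\ge\epsilon/2$ for every $u$. By Lévy's zero–one law, $\nu_{Z_j}(E)\to\mathbf 1_E(Z_\infty)$ almost surely. Hence $\nu(E)=1$. $\square$

Fix such a $\Lambda$.

**Lemma 6.2.** *There are $L\ge1$ and $\beta\in(0,1)$ such that, for every $n$ and every good $Q\in\mathcal Q_n$,*
$$\sum_{Q'\in\mathcal Q_{n+L},\ Q'\subseteq Q}\sqrt{\nu(Q')m(Q')}\le\beta\sqrt{\nu(Q)m(Q)}.$$

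*Proof.* Otherwise, for each $j\geq2$ there is a good cube $Q^j$, with branch $g_j$, for which the inequality fails with $L=j$ and $\beta=1-1/j$. Then $\nu(Q^j)>0$. By the Cauchy–Schwarz inequality,
$$\sum_{Q'}\Bigl|\frac{\nu(Q')}{\nu(Q^j)}-\frac{m(Q')}{m(Q^j)}\Bigr|\le2\sqrt{1-(1-1/j)^2}\to0, \tag{6.3}$$
where $Q'$ runs over the subcubes of $Q^j$ that are $j$ generations deeper.

After passing to a subsequence, all $g_j$ are defined on the same disc $U_i$, and $g_j^{-1}(x_{Q^j})\to y\in X$. By (F2) and (6.1), we may also assume that $\|g_j'\|^\delta/m(Q^j)$ converges uniformly on $U_i$ to a positive continuous function $\varphi$. A small chart disc $D\subseteq U_i$ about $y$ satisfies $g_j(X\cap D)\subseteq Q^j$ for all large $j$.

The sets $g_j^{-1}(Q')$ have diameter $O(4^{-j})$. So (6.3) implies that
$$\frac{g_j^*\nu}{\nu(Q^j)}-\frac{g_j^*m}{m(Q^j)}\to0$$
vaguely on $D$. The second term converges to $\varphi m$. Hence $\varphi m\in\mathcal M(D)$, contrary to Theorem 5.1. $\square$

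### 6.2. Proof of Theorem 1.1

Let $G_n(x)$ be the number of indices $j<n$ with $j\equiv n\pmod L$ for which $Q_j(x)$ is good. Put
$$Y_n(x):=\beta^{-G_n(x)}\sqrt{m(Q_n(x))/\nu(Q_n(x))}.$$
Apply Lemma 6.2 on good cubes and the Cauchy–Schwarz inequality on the others. This gives $\mathbb E_\nu(Y_{n+L}\mid\mathcal Q_n)\le Y_n$. So along each residue class modulo $L$, the sequence $Y_n$ is a nonnegative supermartingale, and it is bounded $\nu$-almost surely. Thus, for $\nu$-a.e. $x$, there is $c(x)>0$ with
$$\nu(Q_n(x))\ge c(x)\,\beta^{-2G_n(x)}\,m(Q_n(x))\qquad(n\ge0). \tag{6.4}$$

By Lemma 6.1, for $\nu$-a.e. $x$, the good indices in some residue class have upper density at least $\epsilon/(2L)$. Hence there are infinitely many $n$ such that $Q_n(x)$ is good and $G_n(x)\ge\epsilon n/(3L)$.

By (6.4), the ratio $\nu(Q_n(x))/m(Q_n(x))$ is therefore unbounded for $\nu$-a.e. $x$. This ratio is a nonnegative martingale with respect to $m$, so it is bounded for $m$-a.e. $x$. We conclude that $\nu\perp m$.

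Along the same indices, (6.1) and (6.4) give
$$\nu\bigl(B(x,3\cdot4^{-n})\bigr)\ge c'(x)\,4^{-n(\delta-\kappa)},\qquad \kappa:=\frac{2\epsilon\log(1/\beta)}{3L\log4}>0. \tag{6.5}$$
So the lower local dimension of $\nu$ is at most $\delta-\kappa$ almost everywhere. It follows that $\dim_H\nu\le\delta-\kappa$; see [PU10, Section 8.6]. Taking $m$ with exponent $\delta_*$ proves that $\dim_H\nu<\delta_*$.

In case (E), all cubes of large generation are good, so (6.5) holds for all large $n$. The upper local dimension is then at most $\delta-\kappa$ almost everywhere, and $\dim_P\nu\le\delta-\kappa$. $\square$

## 7. Self-similarity graphs and tile graphs

### 7.1. Proof of Theorem 1.2

The oriented edges leaving a vertex $u$ of positive level are the lifts of those leaving $\sigma^{|u|-1}u$. So (W1) and (W2) hold with $N=1$, and Lemma 3.1 applies.

We first justify the examples of nonamenable walks. For a descending walk, $P^n(u,v)$ is at most the $n$-th power of the largest step probability, which is less than $1$. For symmetric weights, the network has bounded total weight at each vertex and contains a spanning $d$-ary tree with weights bounded below. So it satisfies a strong isoperimetric inequality. Its Markov operator then has norm less than $1$ [Wo00, Section 10], which gives the required bound.

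Now let the walk be nonamenable. By the Cauchy–Schwarz inequality and Lemma 3.1(4),
$$\mathbb E_v\,r(Z_j)\le\Bigl(\sum_uP^j(v,u)^2\Bigr)^{1/2}\Bigl(\sum_{||u|-|v||\le j}r(u)^2\Bigr)^{1/2}\lesssim\theta^{j/2}(j+1)^{1/2},$$
uniformly in $v$. For fixed $j$, the left side tends to $0$ as $|v|\to\infty$. By dominated convergence,
$$\mathbb E_v\sum_{j\ge0}r(Z_j)\to0\qquad\text{as }|v|\to\infty. \tag{7.1}$$

Take a disc $U$ centered in $X$ with $\overline{2U}\subseteq\Omega$. The iterated preimages of $x_0$ accumulate on all of $X$. So there are vertices $v$ of arbitrarily high level with $z(v)\in\frac12U$. By (7.1) and Lemma 3.1, we can choose $v$ so that the following holds with probability at least $1/2$. The walk from $v$ never visits the root, its level tends to infinity, all its moves lie in $U$, and its position converges.

Let $u\in\Gamma_1$. Lift the tree path from the root to $v$ under $f$, starting at $u$. The result is a descending path from $u$ to a vertex $v'$ with $\sigma v'=v$, and the walk follows it with positive probability. Now lift the event above from $v$ to $v'$. The lifted trajectories stay in positive levels and converge to points of $f^{-1}(\overline U)\subseteq\Omega$. This proves (W3), and Theorem 1.1 applies.

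For the uniform descent from the root, $z(Z_n)$ is uniformly distributed on $f^{-n}(x_0)$. So $\nu$ is the measure of maximal entropy [Ly83]. For an exceptional map, this measure is equivalent to arc length on $X$ or to area, and these are conformal after normalization. $\square$

### 7.2. Proof of Theorem 1.3

The simple random walk is regular for two reasons. First, $f$ is a local homeomorphism of $X$, so $\sigma$ maps the neighbors of a long word $u$ bijectively to those of $\sigma u$. Second, the graph contains the tree of words of an irreducible subshift of positive entropy, and this tree is transient.

Let $P$ be any regular walk. Let $S$ be the set of words of a fixed large length $N_1$. For each $s\in S$, choose $x_s$ in the interior of $A_s$ relative to $X$. The tiles of level $N_1+n$ are exactly the sets $g(A_s)$, where $s\in S$ and $g$ is a branch of order $n$ on a small disc containing $A_s$. The correspondence
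$$g(A_s)\leftrightarrow(s,n,g(x_s))$$
identifies these tiles with $\Gamma_n$ and respects the shifts. From now on, levels are counted in $\Gamma$.

We observe the walk only while it is in $\Gamma$. By transience this does not change its limit, and it changes the transition probabilities at only finitely many vertices. The harmonic measure from the empty word is a finite convex combination of measures $\nu_u$. So it suffices to verify the Assumptions.

For large $N$, every step from a level at least $N$ joins nearby points. Represent each step from $\Gamma_N$ by the straight segment between the two positions. Since $P$ commutes with $\sigma$ and $f$ is injective on small discs, induction on the level shows that all deeper steps are the lifts of these segments, with the same probabilities. This is (W1), and (W2) is clear.

By transience, there is a vertex $v$ from which the walk stays in levels at least $N$ forever with positive probability. Let $u\in\Gamma_N$. By (F3), some branch of positive order maps $A_v$ into the interior of $A_u$. Its image is the tile of a proper descendant $v'$ of $u$. The walk can descend from $u$ to $v'$ through children. By lifting, it then stays in levels greater than $N$ forever with positive probability.

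Lifting once more, we obtain $\epsilon'>0$ such that, from any vertex of level $n\ge N$, the walk stays in levels greater than $n$ at all positive times with probability at least $\epsilon'$. So the expected number of visits to level $n$ is at most $1/\epsilon'$. The sizes $r(u)$ decay exponentially with the level. Hence $\sum_jr(Z_j)<\infty$ almost surely, and $z(Z_j)$ converges to a point of $X\subseteq\Omega$. This proves (W3). The first statement of the theorem now follows from Theorem 1.1.

Suppose finally that the repeller is linear, and put $m:=\mathcal H^\delta|_X$. The boundaries of tiles relative to $X$ are $m$-null; see [PU10, Section 4.5]. For a sufficiently long word $u$, the tile $A_u$ lies in a small disc inside an affine chart $\psi$. Let $m_u$ be the probability measure proportional to $|\psi'|^\delta m|_{A_u}$. It does not depend on the choice of the affine chart, and $f_*m_u=m_{\sigma u}$.

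Let the walk step from such a word $u$ to its child $u'$ with probability $m_u(A_{u'})$. Let it choose children uniformly from shorter words. This walk is regular. The measure $m_{u'}$ is the normalized restriction of $m_u$ to $A_{u'}$, so the harmonic measure from $u$ is $m_u$. The harmonic measure from the empty word is a combination, with positive coefficients, of the $m_u$ over all words $u$ of one fixed length. It is therefore equivalent to $m$. $\square$
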